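\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lemmaA}{Lemma A}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^{2n-1}}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\pv}{\mathrm{p.v.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

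\begin{document}

\title[Bilinear Rough Singular Integrals at the Critical Integrability]{Bilinear Rough Singular Integrals at the Critical Integrability via the Full Range of Bounds for the Triangular Hilbert Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rough singular integral operator, Bilinear operator, Triangular Hilbert transform, Method of rotations, Heat flow}

\begin{abstract}
We prove, in every dimension, that a bilinear singular integral operator with a rough homogeneous kernel is bounded from $L^{p_1}\times L^{p_2}$ to $L^p$ whenever the odd part of the kernel is merely integrable on the unit sphere and its even part belongs to the Hardy space $H^1$ there. Here $1<p_1,p_2,p<\infty$ and $1/p=1/p_1+1/p_2$, and this range cannot be enlarged. The main step is to show that the triangular Hilbert transform is bounded for exactly these exponents. It was previously known to be bounded from $L^3\times L^3$ to $L^{3/2}$.
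\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

For a nonzero vector $\theta=(\theta_1,\theta_2)\in\R^n\times\R^n$, the directional bilinear Hilbert transform of two Schwartz functions $f_1,f_2$ on $\R^n$ is
\[
\cB_\theta(f_1,f_2)(x):=\pv\int_\R f_1(x-t\theta_1)f_2(x-t\theta_2)\,\frac{dt}{t},\qquad x\in\R^n.
\]
We study its $L^{p_1}\times L^{p_2}\to L^p$ bounds in the range
\begin{equation}\label{E:range}
1<p_1,p_2,p<\infty,\qquad \frac1p=\frac1{p_1}+\frac1{p_2}.
\end{equation}
Such bounds, uniform in $\theta$, are what the method of rotations requires in order to treat bilinear singular integrals with rough kernels. We discuss the operators $\cB_\theta$ first and then turn to this application.

For $n=1$, the uniform bounds in the whole range \eqref{E:range} are due to Uraltsev and Warchalski \cite{UW}, who completed a line of work going back to Lacey and Thiele \cite{LT}. For $n\ge2$, the vectors $\theta_1,\theta_2$ are typically independent. The model case $n=2$, $\theta=(e_1,e_2)$ is the \emph{triangular Hilbert transform}, see \cite{DT,KTZ}. Until recently, the available estimates for this operator grew with the number of scales \cite{DKT,ZK}. The preprint \cite{OA} of OpenAI then established its $L^3\times L^3\to L^{3/2}$ boundedness, even for maximal truncations. We are not aware of an earlier bound at any other exponents.

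Our basic estimate concerns a localized version of the dual form. Let $g_s(t):=(2\pi s)^{-1/2}e^{-t^2/(2s)}$, and let $\Pi:=\{u\in\R^3:u_1+u_2+u_3=0\}$ carry the measure $du=du_1du_2$. Any other pair of coordinates gives the same measure. For bounded measurable functions $A,B,C$ on $\R^2$ we put
\[
\Lambda_{u,s}(A,B,C):=s^{3/2}\int_{\R^3}A(x,y)B(y,z)C(z,x)\,g_s'(x-u_1)g_s'(y-u_2)g_s'(z-u_3)\,dxdydz
\]
and
\[
\cN(A,B,C):=\int_0^\infty\int_\Pi|\Lambda_{u,s}(A,B,C)|\,du\,\frac{ds}{s}.
\]

\begin{proposition}\label{P:main}
Let $0<\varepsilon<1$ and $0<\delta\le1$. Suppose that $A,B,C:\R^2\to[-1,1]$ satisfy
\[
\|A\|_{L^1(\R^2)}\le\delta,\qquad \|B\|_{L^1(\R^2)}\le1,\qquad \|C\|_{L^1(\R^2)}\le1.
\]
Then $\cN(A,B,C)\lesssim_\varepsilon\delta^{1-\varepsilon}$.
\end{proposition}

The power of $\delta$ can be taken arbitrarily close to $1$, and this yields all admissible exponents at once.

\begin{theorem}\label{T:triangular}
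Assume \eqref{E:range}. Then
\begin{equation}\label{E:triangular}
\|\cB_\theta(f_1,f_2)\|_{L^p(\R^n)}\lesssim_{p_1,p_2}\|f_1\|_{L^{p_1}(\R^n)}\|f_2\|_{L^{p_2}(\R^n)}
\end{equation}
for all Schwartz functions $f_1,f_2$, uniformly in $n$ and $\theta$.

Conversely, let $1\le p_1,p_2\le\infty$ and $1/p=1/p_1+1/p_2$. If \eqref{E:triangular} holds for $n=2$ and $\theta=(e_1,e_2)$, then the exponents satisfy \eqref{E:range}.
\end{theorem}

The proof of Proposition~\ref{P:main} is set in the framework of \cite{OA}, where $\Lambda_{u,s}$ is written as a cyclic trace of three matrices and controlled by the dissipation of a spectral energy under the heat flow. Earlier forms of such telescoping arguments appear in \cite{Du,Ko}. From \cite{OA} we take the energy of two edges meeting at a vertex, the integration by parts over $\Pi$, the order comparison in Lemma~\ref{L:order}(i), the estimate of a cubic trace, and the use of two Gaussian widths. We reprove these in the form that we need.

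Three new ingredients lead to the power $\delta^{1-\varepsilon}$. First, we normalize $A$ by Gaussian averages of its rows and columns. This turns $A$ into a contraction and moves the small parameter onto $B$ and $C$, while the motion of the weights costs only an entropy of size $\delta\log(e/\delta)$. Second, we prove an asymmetric trace inequality which exploits the operator norm of this contraction, at the price of two square functions. Third, we place these square functions in an infinite system of inequalities and solve it by a discrete maximum principle.

\medskip

We now come to the application. Let $\nu$ be the normalized surface measure on $\Sph$, and let $\Omega\in L^1(\Sph)$ have mean zero. The associated rough bilinear singular integral is
\[
T_\Omega(f_1,f_2)(x):=\pv\int_{\R^{2n}}\frac{\Omega(y/|y|)}{|y|^{2n}}f_1(x-y_1)f_2(x-y_2)\,dy,\qquad y=(y_1,y_2).
\]
The case $\Omega\in L^q(\Sph)$ with $q>1$ is treated in \cite{DS,GHH,HP}. Dosidis, Park and Slav\'ikov\'a \cite[Theorem 3]{DPS} proved the $L^{p_1}\times L^{p_2}\to L^p$ boundedness of $T_\Omega$ for $1<p_1,p_2\le\infty$ and $1\le p<\infty$ under the assumption
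\[
\Omega\in L(\log L)^{\alpha}(\Sph),\qquad \alpha\ge1+\max\Big\{\frac1{p_1},\frac1{p_2},\frac1{p'}\Big\},
\]
and Haar \cite{Haar} gave a multilinear extension. The exponent was lowered to $\alpha=1$ by Dan and Xue \cite{DX} for $n=1$ in the range \eqref{E:range}, and by Cen \cite{Cen} in all dimensions and in the whole range of \cite{DPS}. No larger Orlicz space suffices, because of even kernels \cite[Corollary 1.4]{Cen}.

The linear theory goes beyond $L\log L$. An odd kernel only needs to be integrable on the sphere \cite{CZ}, and an even kernel only needs to belong to the Hardy space there \cite{Co,RW}. We recall that an \emph{atom} on $\Sph$ is a function of mean zero which is supported in a cap of some radius $r\le2$ and is bounded by $r^{1-2n}$. A function of mean zero belongs to $H^1(\Sph)$ if it equals $\sum_jc_ja_j$ with atoms $a_j$ and $\sum_j|c_j|<\infty$. Its norm is the infimum of these sums, see \cite{CW}. We write $\Omega_o$ and $\Omega_e$ for the odd and the even part of $\Omega$. Our main application says that the linear hypotheses suffice in the bilinear setting.

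\begin{theorem}\label{T:rough}
Let $n\ge1$ and assume \eqref{E:range}. Suppose that $\Omega\in L^1(\Sph)$ has mean zero and that $\Omega_e\in H^1(\Sph)$. Then
\begin{equation}\label{E:rough}
\|T_\Omega(f_1,f_2)\|_{L^p(\R^n)}\lesssim_{n,p_1,p_2}\big(\|\Omega_o\|_{L^1}+\|\Omega_e\|_{H^1}\big)\|f_1\|_{L^{p_1}(\R^n)}\|f_2\|_{L^{p_2}(\R^n)}
\end{equation}
for all Schwartz functions $f_1,f_2$.

Conversely, let $1\le p_1,p_2\le\infty$ and $1/p=1/p_1+1/p_2$. If \eqref{E:rough} holds for all odd $\Omega\in L^1(\Sph)$, then the exponents satisfy \eqref{E:range}.
\end{theorem}

The functions of mean zero in $L\log L$ form a proper subspace of $H^1$. Hence, in the range \eqref{E:range}, Theorem~\ref{T:rough} strictly improves the bounds for $T_\Omega$ in \cite{Cen,DPS}, and for odd kernels it removes the logarithm altogether. The case $n=1$ of \eqref{E:rough} is due to Dan and Xue \cite[Theorem 1.2]{DX}, following \cite{DGHST}. For $n\ge2$, the odd case of \eqref{E:rough} is equivalent to the corresponding bound for the triangular Hilbert transform. It could therefore be deduced from \cite{OA} when $p_1=p_2=3$.

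The converse part shows that Theorem~\ref{T:rough} cannot be extended to the boundary cases $p=1$ or $p_i=\infty$, which are covered in \cite{Cen,DPS} for smaller classes of kernels. We do not treat maximal truncations or operators of higher multilinearity.

\medskip

{\bf Organization of the paper.}
Section~\ref{S:prelim} collects the matrix inequalities. The weighted estimates at the core of the argument are proved in Section~\ref{S:weighted}. Sections~\ref{S:prop}, \ref{S:triangular} and \ref{S:rough} contain the proofs of Proposition~\ref{P:main}, Theorem~\ref{T:triangular} and Theorem~\ref{T:rough}.

\medskip

{\bf Notation.}
All matrices are real and finite. We write $R^T$ for the transpose, $\|R\|$ for the operator norm and $\|R\|_2$ for the Hilbert--Schmidt norm. Vectors are multiplied and divided entrywise, and are identified with diagonal matrices. The relation $X\lesssim Y$ means that $X$ is at most a constant times $Y$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. In Sections~\ref{S:prelim}--\ref{S:prop}, a number $0<\gamma\le1/2$ is fixed. The constants there depend only on $\gamma$, unless a subscript says otherwise. In particular, they never depend on the sizes of the matrices.

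\section{Preliminaries}\label{S:prelim}

\subsection{A quadratic form on symmetric matrices}
Let $\eta>0$. For a positive semidefinite matrix $S$ with eigenvalues $\lambda_i$ and a symmetric matrix $X$, we define
\[
\cG_S(X):=\sum_{i,j}(\lambda_i+\lambda_j+\eta)^{\gamma-1}X_{ij}^2,
\]
where the entries are taken in an orthonormal eigenbasis of $S$. Let $R$ be a rectangular matrix and let $h$ be symmetric. By the singular value decomposition, $\cG_{R^TR}(R^ThR)$ increases, as $\eta\downarrow0$, to
\begin{equation}\label{E:Gamma}
\Gamma(R,h):=\sum_{i,j:\ \lambda_i\lambda_j>0}\lambda_i\lambda_j(\lambda_i+\lambda_j)^{\gamma-1}h_{ij}^2.
\end{equation}
In \eqref{E:Gamma}, the eigenvalues and the eigenbasis are those of $RR^T$. Adding zero columns to $R$ does not change $\Gamma(R,h)$.

\begin{lemma}\label{L:order}
{\rm(i)} If $0\le S\le cS'$ with $c\ge1$, then $\cG_{S'}(X)\le c\,\cG_S(X)$.

{\rm(ii)} If $O$ is an orthogonal projection, then $\Gamma(RO,h)\le\Gamma(R,h)$.
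\end{lemma}

\begin{proof}
We have $t^{\gamma-1}=c_\gamma\int_0^\infty(t+r)^{-1}r^{\gamma-1}dr$ with $c_\gamma>0$. Completing the square in each entry gives
\[
\cG_S(X)=c_\gamma\int_0^\infty\max_{Y=Y^T}\tr\big(2XY-2YSY-(\eta+r)Y^2\big)\,r^{\gamma-1}dr.
\]
Thus $\cG_S(X)$ decreases as $S$ increases, and (i) follows from $\cG_{S'}(X)\le c\,\cG_{cS'}(X)$. For the pair $(OSO,OXO)$, the maximizer satisfies $Y=OYO$. For such $Y$, the trace has the same value as for the pair $(S,X)$. Hence $\cG_{OSO}(OXO)\le\cG_S(X)$, which gives (ii) when $S=R^TR$, $X=R^ThR$ and $\eta\downarrow0$.
\end{proof}

\begin{lemma}\label{L:split}
Let $\tau>0$ and let $P$ be the spectral projection of $RR^T$ corresponding to $[0,\tau^2]$. Every symmetric $h$ can be written as $h=PhP+Z+Z^T$, where
\[
\|ZR\|_2^2\lesssim\tau^{-2\gamma}\,\Gamma(R,h)\qquad\text{and}\qquad\|R^TPhPR\|_2^2\lesssim\tau^{2-2\gamma}\,\Gamma(R,h).
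\]
\end{lemma}

\begin{proof}
Arrange the eigenvalues $\lambda_i$ of $RR^T$ increasingly. If $\lambda_i>\tau^2$, put $Z_{ij}=h_{ij}$ for $j<i$ and $Z_{ii}=h_{ii}/2$. Let all other entries of $Z$ vanish. Then $\|ZR\|_2^2=\sum\lambda_jZ_{ij}^2$, and $\lambda_i(\lambda_i+\lambda_j)^{\gamma-1}\ge\tau^{2\gamma}/2$ whenever $Z_{ij}\ne0$. This proves the first bound. The second one holds because its left-hand side is the sum of $\lambda_i\lambda_jh_{ij}^2$ over $\lambda_i,\lambda_j\le\tau^2$.
\end{proof}

\subsection{Derivatives of trace functionals}
We use the classical Daleckii--Krein formula, see \cite[Section V.3]{Bh}.

\begin{lemmaA}
Let $\Phi$ be real analytic on an open interval containing the eigenvalues $\lambda_i$ of a symmetric matrix $S$. Then $\tr\Phi(\cdot)$ is smooth near $S$. Its first differential is $X\mapsto\tr(\Phi'(S)X)$, and its second differential is given in an orthonormal eigenbasis of $S$ by
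\[
\cH_S(X,Y)=\sum_{i,j}\frac{\Phi'(\lambda_i)-\Phi'(\lambda_j)}{\lambda_i-\lambda_j}X_{ij}Y_{ij}.
\]
The quotient is read as $\Phi''(\lambda_i)$ if $\lambda_i=\lambda_j$.
\end{lemmaA}

From now on, $\Phi(t):=\int_0^t\big((r+\eta)^\gamma-\eta^\gamma\big)\,dr$. For $t\ge0$ we have
\begin{equation}\label{E:Phi}
0\le\Phi'(t)\le\min\{t^\gamma,\ t(t+\eta)^{\gamma-1}\}.
\end{equation}
If $t>r>0$, then $(t^\gamma-r^\gamma)/(t-r)$ lies between $\gamma t^{\gamma-1}$ and $t^{\gamma-1}$. Consequently, for $S\ge0$,
\begin{equation}\label{E:hessian}
\cH_S(X,X)\sim\cG_S(X),\qquad|\cH_S(X,Y)|\lesssim\cG_S(X)^{1/2}\cG_S(Y)^{1/2}.
\end{equation}

Suppose that $S=RR^T$ and $\|R\|\le2$. Then, for every matrix $U$ of the same shape as $R$ and all symmetric $\rho$ and $X$,
\begin{align}
\cG_S(UR^T+RU^T)&\lesssim\|U\|_2^2,\label{E:aux1}\\
|\tr(\Phi'(S)\rho X)|&\lesssim\cG_S(X)^{1/2}\|\rho R\|_2.\label{E:aux2}
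\end{align}
Indeed, $RU^T=S^{1/2}U'$ with $\|U'\|_2\le\|U\|_2$ by the polar decomposition, so \eqref{E:aux1} follows from $\lambda_i(\lambda_i+\lambda_j+\eta)^{\gamma-1}\lesssim1$. The trace in \eqref{E:aux2} equals $\sum\Phi'(\lambda_i)\rho_{ij}X_{ij}$. Since $\Phi'$ is increasing, \eqref{E:Phi} at $t=\lambda_i+\lambda_j$ gives
\[
\Phi'(\lambda_i)^2(\lambda_i+\lambda_j+\eta)^{1-\gamma}\le(\lambda_i+\lambda_j)^{1+\gamma}\lesssim\lambda_i+\lambda_j.
\]
It remains to apply the Cauchy--Schwarz inequality and $\sum(\lambda_i+\lambda_j)\rho_{ij}^2=2\|\rho R\|_2^2$.

\subsection{An asymmetric trace inequality}
Consider three finite index sets, which we call the vertices $1,2,3$. Let $\bA,\bB,\bC$ be matrices whose rows and columns are indexed by the pairs of vertices $(1,2)$, $(2,3)$ and $(3,1)$, respectively. Given $\kappa>0$, we form the block matrices
\begin{equation}\label{E:stars}
R_1:=\big[\,\kappa\bA\ \ \bC^T\big],\qquad R_2:=\big[\,\kappa\bA^T\ \ \bB\,\big],\qquad R_3:=\big[\,\bC\ \ \bB^T\big].
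\end{equation}
The rows of $R_v$ are indexed by the vertex $v$, and its columns by the other two vertices.

\begin{lemma}\label{L:trace}
Let $\|\bA\|\le1$, and let $h_v$ be a symmetric matrix at the vertex $v$ with $\|h_v\|\le2$. Then
\[
|\tr(h_1\bA h_2\bB h_3\bC)|\lesssim\|\bA h_2\bB\|_2^2+\|\bC h_1\bA\|_2^2+\kappa^{-2\gamma}\sum_{v=1}^3\Gamma(R_v,h_v).
\]
\end{lemma}

\begin{proof}
Write $h_3=Ph_3P+Z+Z^T$ by Lemma~\ref{L:split} with $R=R_3$ and $\tau=\kappa$. The terms $Z$ and $Z^T$ contribute at most
\[
2\|\bA h_2\bB\|_2\|Z\bC\|_2+2\|\bC h_1\bA\|_2\|Z\bB^T\|_2.
\]
This is acceptable, since $\|Z\bC\|_2^2+\|Z\bB^T\|_2^2=\|ZR_3\|_2^2\lesssim\kappa^{-2\gamma}\Gamma(R_3,h_3)$.

For the remaining term we adapt the mixed trace estimate of \cite{OA}. Let
\[
M:=\begin{pmatrix}0&\kappa\bA&\bC^TP\\ \kappa\bA^T&0&\bB P\\ P\bC&P\bB^T&0\end{pmatrix},
\]
and extend each $h_v$ by zero to the other two vertices. The remaining term equals $\kappa^{-1}\tr(h_1Mh_2Mh_3M)$. Since $\|PR_3\|\le\kappa$, we have $\|M\|\le2\kappa$.

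Up to a zero block, the $v$-th block row $M_v$ of $M$ is $R_vO_v$ with an orthogonal projection $O_v$. Namely, $O_v=\diag(I,P)$ for $v=1,2$, and $O_3$ is the spectral projection of $R_3^TR_3$ corresponding to $[0,\kappa^2]$. Moreover, $Mh_vM=M_v^Th_vM_v$ and $M^2\ge M_v^TM_v$. The two parts of Lemma~\ref{L:order} therefore give
\begin{equation}\label{E:compare}
\Gamma(M,h_v)\le\Gamma(M_v,h_v)\le\Gamma(R_v,h_v).
\end{equation}

Let $m_i$ be the eigenvalues of $M$, arranged so that $|m_i|$ increases. In the corresponding eigenbasis,
\[
\tr(h_1Mh_2Mh_3M)=\sum_{i,j,l}m_im_jm_l(h_1)_{ij}(h_2)_{jl}(h_3)_{li}.
\]
We split the triples into the sets $\{j,l\le i\}$, $\{i<j,\ l\le j\}$ and $\{i,j<l\}$. For fixed $i$, the absolute value of the sum over $j,l\le i$ is at most
\[
|m_i|\,\|h_2\|\Big(\sum_{j\le i}m_j^2(h_1)_{ij}^2\Big)^{1/2}\Big(\sum_{l\le i}m_l^2(h_3)_{il}^2\Big)^{1/2}.
\]
The other two sets are treated in the same way, by fixing $j$ or $l$. As $|m_i|\le(2\kappa)^{1-2\gamma}|m_i|^{2\gamma}$, we obtain
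\[
|\tr(h_1Mh_2Mh_3M)|\lesssim\sum_{v=1}^3\sum_{j\le i}|m_i|m_j^2(h_v)_{ij}^2\lesssim\kappa^{1-2\gamma}\sum_{v=1}^3\Gamma(M,h_v).
\]
Together with \eqref{E:compare}, this proves the lemma.
\end{proof}

\section{Weighted energy and square function estimates}\label{S:weighted}

\subsection{The weighted matrices}\label{SS:setup}
Let $A,B,C$ and $\delta$ be as in Proposition~\ref{P:main}. In this section we also assume that there is a finite family $\cJ$ of disjoint bounded intervals such that $A,B,C$ are constant on each rectangle $x\times y$ with $x,y\in\cJ$, and vanish outside these rectangles. We regard $A,B,C$ as matrices, each of the three vertices being a copy of $\cJ$.

For $r\in\R$ and $s>0$, define the positive vector $\mu[r,s]$ by
\[
\mu[r,s](x):=\int_xg_s(t-r)\,dt,\qquad x\in\cJ.
\]
Its entries solve the heat equation $2\,\partial\mu/\partial s=\partial^2\mu/\partial r^2$, their sum is at most $1$, and $\int_\R\mu[r,s](x)\,dr=|x|$.

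We fix five \emph{widths} $\sigma_1,\sigma_2,\sigma_3,\wt\sigma_1,\wt\sigma_2\in\{1,2\}$ and introduce five independent \emph{centers} $u_1,u_2,u_3,\wt u_1,\wt u_2$. Put $\mu_v:=\mu[u_v,\sigma_vs]$ for $v=1,2,3$ and $\wt\mu_v:=\mu[\wt u_v,\wt\sigma_vs]$ for $v=1,2$. The weights
\[
d_1(x):=\delta+\sum_y|A(x,y)|\,\wt\mu_2(y),\qquad d_2(y):=\delta+\sum_x|A(x,y)|\,\wt\mu_1(x)
\]
take values in $[\delta,2]$. We define
\begin{equation}\label{E:matrices}
\bA:=\mu_1^{1/2}d_1^{-1/2}A\,d_2^{-1/2}\mu_2^{1/2},\qquad
\bB:=\mu_2^{1/2}d_2^{1/2}B\,\mu_3^{1/2},\qquad
\bC:=\mu_3^{1/2}C\,d_1^{1/2}\mu_1^{1/2}.
\end{equation}
The matrices $R_v$ are given by \eqref{E:stars} with $\kappa:=\delta^2$, and we abbreviate $\Delta:=\delta\log(e/\delta)$.

We use the normalized derivatives
\[
\partial_v:=\sqrt s\,\frac{\partial}{\partial u_v}\quad(v=1,2,3),\qquad D_1:=\sqrt s\,\frac{\partial}{\partial\wt u_2},\qquad D_2:=\sqrt s\,\frac{\partial}{\partial\wt u_1}.
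\]
Among the five vectors $\mu_1,\mu_2,\mu_3,d_1,d_2$, the derivative $\partial_v$ acts only on $\mu_v$, and $D_w$ acts only on $d_w$. The index $w$ always ranges over $\{1,2\}$. Let
\[
H_v:=\frac{\partial_v\mu_v}{\mu_v},\qquad\omega_w:=\frac{D_wd_w}{d_w},\qquad\cI:=\sum_w\sum_x\mu_w(x)d_w(x)\omega_w(x)^2.
\]
\emph{After all derivatives have been taken, we always set $\wt u_1=u_1$ and $\wt u_2=u_2$.} With this convention, we fix $0<a<b<\infty$ and write
\[
\iint U:=\int_a^b\int_\Pi U\,du\,\frac{ds}{s}.
\]
The aim of this section is to prove the next two lemmas.

\begin{lemma}\label{L:energy}
Let $v\in\{1,2,3\}$, and let $R$ be either $R_v$ or one of its two blocks. For every choice of the widths,
\[
\iint\Gamma(R,H_v)\lesssim\Delta.
\]
\end{lemma}

\begin{lemma}\label{L:square}
Suppose that $\wt\sigma_1=\sigma_1$ and $\wt\sigma_2=\sigma_2$. Then $\|\bA\|\le1$ and
\[
\iint\big(\|\bA H_2\bB\|_2^2+\|\bC H_1\bA\|_2^2\big)\lesssim\delta^{-24\gamma}\Delta.
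\]
\end{lemma}

\subsection{Two auxiliary results}
Since $d_w\ge\delta$, we have $\kappa^2\bA(x,y)^2\le\delta^2\mu_1(x)\mu_2(y)|A(x,y)|$. It follows that each of $\kappa\bA,\bB,\bC$ has Hilbert--Schmidt norm at most $\sqrt2$. Moreover, if $\mathbf r$ is a row or a column of one of these matrices which is indexed by an element $x$ of the vertex $w$, then
\begin{equation}\label{E:rows}
|\mathbf r|^2\le\mu_w(x)d_w(x).
\end{equation}

\begin{lemma}\label{L:entropy}
We have $\iint\cI\lesssim\Delta$ and, for each $s>0$,
\[
\int_\Pi\big(\|\kappa\bA\|_2^2+\|\bB\|_2^2+\|\bC\|_2^2\big)\,du\le5\delta.
\]
\end{lemma}

\begin{proof}
The integral of $\|\kappa\bA\|_2^2$ over $\Pi$ is at most $\|A\|_{L^1}\le\delta$. Also,
\[
\|\bB\|_2^2\le\delta\sum_{y,z}|B(y,z)|\mu_2(y)\mu_3(z)+\sum_{x,y}|A(x,y)|\wt\mu_1(x)\mu_2(y),
\]
and the integral of the right-hand side is $\delta\|B\|_{L^1}+\|A\|_{L^1}\le2\delta$. The matrix $\bC$ is treated in the same way.

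Let $\varphi(t):=t\log(t/\delta)-t+\delta$. Then $\varphi''(t)=1/t$ and $0\le\varphi(t)\le(t-\delta)\log(2/\delta)$ on $[\delta,2]$. Integrating first in $u_1$ and then using the heat equation for $d_1(x)$, we get
\begin{align*}
\iint\mu_1(x)d_1(x)\omega_1(x)^2&=|x|\int_a^b\int_\R\Big(\frac{\partial d_1(x)}{\partial\wt u_2}\Big)^2\frac{d\wt u_2\,ds}{d_1(x)}
=-\frac{2|x|}{\wt\sigma_2}\Big[\int_\R\varphi(d_1(x))\,d\wt u_2\Big]_{s=a}^{s=b}\\
&\le2\log(2/\delta)\sum_y|A(x,y)|\,|x|\,|y|.
\end{align*}
The sum over $x$ is at most $2\delta\log(2/\delta)$. The part of $\cI$ with $w=2$ is symmetric.
\end{proof}

By an \emph{energy} we mean a nonnegative smooth function $\cE$ of the entries of $\bA,\bB,\bC$ which vanishes at the origin. Through \eqref{E:matrices}, it is a function of the five vectors $\mu_1,\mu_2,\mu_3,d_1,d_2$. Keeping four of these vectors fixed, we set
\[
Q_v:=\frac{d^2}{dt^2}\Big|_{t=0}\cE(\mu_v+t\,\partial_v\mu_v),\qquad\wt Q_w:=\frac{d^2}{dt^2}\Big|_{t=0}\cE(d_w+t\,D_wd_w).
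\]
The point of the next lemma is that the derivatives $D_w\partial_w\cE$ do not occur in it, and that only one derivative of the form $\partial_{v'}\partial_{v''}\cE$ does.

\begin{lemma}\label{L:heat}
There is an absolute constant $c_0$ such that, for every energy $\cE$ and any two distinct vertices $v',v''$,
\begin{align*}
\sum_{v=1}^3\sigma_v\iint Q_v\le{}&2\int_\Pi\cE\big|_{s=a}\,du\\
&+c_0\iint\Big(|\partial_{v'}\partial_{v''}\cE|+\sum_{w}\sum_{v\ne w}|D_w\partial_v\cE|+|D_1D_2\cE|+\sum_w|\wt Q_w|\Big).
\end{align*}
\end{lemma}

\begin{proof}
Any two coordinates of $u\in\Pi$ control $|u|$. Hence the entries of $\bA,\bB,\bC$ and all their derivatives have Gaussian decay on $\Pi$, uniformly for $s\in[a,b]$, and so do $\cE$ and its derivatives. This justifies the operations below. The heat equation and the chain rule give
\begin{equation}\label{E:heat}
2s\frac{\partial\cE}{\partial s}=\sum_{v=1}^3\sigma_v\big(\partial_v^2\cE-Q_v\big)+\sum_w\wt\sigma_{3-w}\big(D_w^2\cE-\wt Q_w\big).
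\end{equation}
The vector fields $\partial_1+D_2-\partial_3$ and $\partial_2+D_1-\partial_3$ are tangent to the plane $\{u\in\Pi,\ \wt u_1=u_1,\ \wt u_2=u_2\}$. Thus, if $U$ is any first derivative of $\cE$,
\begin{equation}\label{E:parts}
\int_\Pi(\partial_1+D_2)U\,du=\int_\Pi(\partial_2+D_1)U\,du=\int_\Pi\partial_3U\,du.
\end{equation}
For second order operators, write $L\equiv L'$ if $\int_\Pi L\cE\,du=\int_\Pi L'\cE\,du$. Call $D_1D_2$ and the operators $D_w\partial_v$ with $v\ne w$ admissible. By \eqref{E:parts},
\[
D_1^2\equiv D_1\partial_3-D_1\partial_2,\qquad D_1\partial_1\equiv D_1\partial_3-D_1D_2,
\]
and the same holds with the indices $1$ and $2$ interchanged. Therefore every second order monomial containing $D_1$ or $D_2$ is equivalent to a combination of admissible ones. By \eqref{E:parts} again, each difference $\partial_v^2-\partial_{v'}\partial_{v''}$ is equivalent to a combination of monomials containing $D_1$ or $D_2$. The lemma follows by applying $\iint$ to \eqref{E:heat} and using $\cE|_{s=b}\ge0$.
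\end{proof}

\subsection{Proof of Lemma \ref{L:energy}}
Let $v_0$ be the vertex indexing the rows of $R$, and let $v',v''$ be the other two. We regard a single block as $R_{v_0}$ with the other block replaced by zero. We apply Lemma~\ref{L:heat} to
\[
\cE:=\tr\Phi(RR^T)=\tr\Phi(R^TR).
\]
Since $\|R\|_2\le2$, we have $\cE\lesssim\|R\|_2^2$. The boundary term is thus $O(\delta)$ by Lemma~\ref{L:entropy}.

For an element $x$ of the vertex $w$, put $\omega(x):=\omega_w(x)$, and put $\omega(x):=0$ at the vertex $3$. By \eqref{E:rows},
\begin{equation}\label{E:fisher}
\sum_{x,y}\big(\omega(x)^2+\omega(y)^2\big)R(x,y)^2\lesssim\cI,\qquad\text{and hence}\qquad\|D_wR\|_2^2\lesssim\cI.
\end{equation}

For each vertex $v$, let $N_v:=R^T$ if $v=v_0$, and $N_v:=R$ otherwise. Then $v$ indexes a block of columns of $N_v$, which we denote by $E_v$. The matrix $S_v:=N_vN_v^T$ is an affine function of $\mu_v$, and $\cE=\tr\Phi(S_v)$. Set
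\[
X_v:=\partial_vS_v=E_vH_vE_v^T,\qquad G_v:=\cG_{S_v}(X_v).
\]
By Lemma A and \eqref{E:hessian}, $Q_v=\cH_{S_v}(X_v,X_v)\sim G_v$. We now estimate the three kinds of error terms.

\smallskip
\emph{Two column derivatives.} We have $S_{v'}=S_{v''}=RR^T$ and $\partial_{v'}\partial_{v''}(RR^T)=0$. So \eqref{E:hessian} gives
\[
|\partial_{v'}\partial_{v''}\cE|=|\cH_{RR^T}(X_{v'},X_{v''})|\lesssim(G_{v'}G_{v''})^{1/2}.
\]

\smallskip
\emph{One weight derivative.} Let $v\ne w$. By \eqref{E:matrices}, the matrix $E_v$ depends on $d_w$ only through a factor $d_w^{\pm1/2}$ in those of its rows which belong to the vertex $w$, if there are any. Hence $D_wE_v=\rho E_v$, where $\rho$ is diagonal and $|\rho(x)|\le|\omega(x)|$. It follows that $D_wX_v=\rho X_v+X_v\rho$, and
\[
D_w\partial_v\cE=\cH_{S_v}(X_v,D_wS_v)+2\tr\big(\Phi'(S_v)\rho X_v\big).
\]
By \eqref{E:hessian}, \eqref{E:aux1}, \eqref{E:aux2} and \eqref{E:fisher}, we conclude that $|D_w\partial_v\cE|\lesssim(G_v\cI)^{1/2}$.

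\smallskip
\emph{Two weight derivatives.} Let $S=RR^T$. Each of $\wt Q_1$, $\wt Q_2$ and $D_1D_2\cE$ has the form
\[
\cH_S(UR^T+RU^T,U'R^T+RU'^T)+2\tr\big(\Phi'(S)UU'^T\big)+2\tr\big(\Phi'(S)RW^T\big),
\]
where $U,U'\in\{D_1R,D_2R\}$, and $W$ is the corresponding second derivative of $R$. The first two terms are $O(\cI)$ by \eqref{E:hessian}, \eqref{E:aux1}, \eqref{E:fisher} and $\|\Phi'(S)\|\lesssim1$. For the last one, note that
\[
|W(x,y)|\lesssim\big(\omega(x)^2+\omega(y)^2\big)|R(x,y)|.
\]
Since $\Phi'(S)R=R\,\Phi'(R^TR)$, each row and each column of this matrix is at most a constant times as long as the corresponding row or column of $R$. We apply the Cauchy--Schwarz inequality along the rows to the part with $\omega(x)^2$, and along the columns to the part with $\omega(y)^2$. By \eqref{E:fisher}, the last term is $O(\cI)$ as well.

\smallskip
We insert these estimates into Lemma~\ref{L:heat}. The integrals $\iint G_v$ are finite, so the terms $(G_v\cI)^{1/2}$ can be absorbed. By Lemma~\ref{L:entropy},
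\begin{equation}\label{E:G}
\iint(G_1+G_2+G_3)\lesssim\Delta+\iint(G_{v'}G_{v''})^{1/2}.
\end{equation}
If one block of $R$ is zero, then the last term vanishes, and all three $\iint G_v$ are $O(\Delta)$. In the general case, replacing the block at $v''$ by zero decreases $RR^T$ and does not change $X_{v'}$. By Lemma~\ref{L:order}(i), it can only increase $G_{v'}$. Hence $\iint G_{v'}\lesssim\Delta$, and likewise $\iint G_{v''}\lesssim\Delta$. Now \eqref{E:G} gives $\iint G_{v_0}\lesssim\Delta$ in all cases. The constant does not depend on $\eta$, and $G_{v_0}$ increases to $\Gamma(R,H_{v_0})$ as $\eta\downarrow0$. This proves the lemma.\qed

\subsection{Proof of Lemma \ref{L:square}}
We now have $\wt\mu_w=\mu_w$, so that
\begin{equation}\label{E:markov}
\sum_y|A(x,y)|\mu_2(y)\le d_1(x),\qquad\sum_x|A(x,y)|\mu_1(x)\le d_2(y).
\end{equation}
For vectors $f$ and $f'$, the Cauchy--Schwarz inequality gives
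\[
|f^T\bA f'|\le\sum_{x,y}|A(x,y)|\,\frac{\mu_2(y)^{1/2}|f(x)|}{d_1(x)^{1/2}}\cdot\frac{\mu_1(x)^{1/2}|f'(y)|}{d_2(y)^{1/2}}\le|f|\,|f'|.
\]
Thus $\|\bA\|\le1$. It suffices to estimate $\iint\|\bA H_2\bB\|_2^2$. The other term is obtained by interchanging the vertices $1$ and $2$ and replacing $(A,B,C)$ by $(A^T,C^T,B^T)$.

On the union of the vertices $1$ and $2$, define
\[
\cA:=\begin{pmatrix}0&\bA\\ \bA^T&0\end{pmatrix},\qquad Y_j:=\cA^j\begin{pmatrix}0\\ \bB\end{pmatrix},\qquad H:=\diag(H_1,H_2),\qquad\omega:=\diag(\omega_1,\omega_2).
\]
By \eqref{E:markov} and induction on $j$, we have $Y_j(x,z)^2\le\mu_w(x)d_w(x)\mu_3(z)$ for $x$ at the vertex $w$. Therefore
\begin{equation}\label{E:Y}
\|\cA\|\le1,\qquad\|Y_j\|_2^2\le\|\bB\|_2^2\le2,\qquad\|\omega Y_j\|_2^2\le\cI.
\end{equation}
We consider the sequence of finite numbers
\[
V_0:=\delta^{-16\gamma}\Delta,\qquad V_m:=\iint\|\cA HY_{m-1}\|_2^2\quad(m\ge1).
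\]
The quantity to be estimated is $V_1$.

\smallskip
\emph{Step 1: A crude bound.} Lemma~\ref{L:split} with $\tau=1$ shows that
\[
\kappa^4\|\cA H\cA\|_2^2\lesssim\Gamma(\kappa\bA,H_1)+\Gamma(\kappa\bA^T,H_2),
\]
while $\kappa^2\|\omega\cA\|_2^2\le\cI$ by \eqref{E:rows}. Lemmas~\ref{L:energy} and \ref{L:entropy} then give
\begin{equation}\label{E:crude}
\iint\big(\|\cA H\cA\|_2^2+\|\cA\omega\cA\|_2^2\big)\lesssim\delta^{-8}\Delta.
\end{equation}
Since $Y_{m-1}=\cA Y_{m-2}$, it follows from \eqref{E:Y} that
\begin{equation}\label{E:crudeV}
V_m\lesssim\delta^{-8}V_0\qquad\text{uniformly in }m\ge2.
\end{equation}

\smallskip
\emph{Step 2: A system of inequalities.} We claim that, for every $m\ge1$,
\begin{equation}\label{E:system}
V_m\lesssim_m\max\big\{(V_kV_l)^{1/2}:\ k,l\ge0,\ k+l\le2m,\ (k,l)\ne(m,m)\big\}.
\end{equation}
We apply Lemma~\ref{L:heat} with $\{v',v''\}=\{1,3\}$ to the energy $\cE:=\|Y_m\|_2^2$. (For $m=1$ and without weights, expressions of this kind appear in \cite{DKST}.) The boundary term is $O(\delta)$ by \eqref{E:Y} and Lemma~\ref{L:entropy}. Put $v(i)=2$ for even $i$ and $v(i)=1$ for odd $i$. Then
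\begin{align*}
\cE=\sum_{z,x_0,\dots,x_{2m}}&\mu_3(z)B(x_0,z)B(x_{2m},z)\prod_{i\text{ odd}}A(x_i,x_{i-1})A(x_i,x_{i+1})\\
&\times\prod_{i=0}^{2m}\mu_{v(i)}(x_i)\prod_{i=1}^{2m-1}d_{v(i)}(x_i)^{-1}.
\end{align*}
Differentiating the factor $\mu_{v(i)}$ inserts $H$ at the position $i$. Differentiating the factor $d_{v(i)}^{-1}$ inserts $-\omega$ there, and this can happen only for $1\le i\le2m-1$. Two insertions $\alpha,\beta\in\{H,\omega\}$ at the positions $i\le j$ produce the term
\[
[\alpha,\beta]_{ij}:=\tr\big(Y_i^T\alpha\,\cA^{j-i}\beta\,Y_{2m-j}\big).
\]
We go through the expressions in Lemma~\ref{L:heat}, using \eqref{E:Y} and $\iint\cI\lesssim V_0$.

(a) As $\cE$ is linear in $\mu_3$, we have $Q_3=0$. Moreover,
\[
\sigma_1Q_1+\sigma_2Q_2=2\sum_{i<j,\ j-i\text{ even}}\sigma_{v(i)}[H,H]_{ij}.
\]
The middle term satisfies $\iint[H,H]_{m-1,m+1}=V_m$. In every term we have $j-i\ge2$, so
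\[
|[H,H]_{ij}|\le\|\cA HY_i\|_2\|\cA HY_{2m-j}\|_2.
\]
The integral of this is at most $(V_kV_l)^{1/2}$ with $k=i+1$ and $l=2m-j+1$. Here $k+l\le2m$, and $(k,l)=(m,m)$ only for the middle term.

(b) The expressions $\wt Q_w$ and $D_1D_2\cE$ are combinations of terms $[\omega,\omega]_{ij}$, each of which is bounded by $\cI$.

(c) The expressions $D_1\partial_2\cE$ and $D_2\partial_1\cE$ are combinations of terms $[\omega,H]_{ij}$ and $[H,\omega]_{ij}$ with $j-i$ odd. In particular, $i<j$. These terms are bounded by $\cI^{1/2}\|\cA HY_{2m-j}\|_2$ and $\cI^{1/2}\|\cA HY_i\|_2$, respectively. Their integrals are $O((V_0V_l)^{1/2})$ with $1\le l\le2m$.

(d) The expressions $\partial_1\partial_3\cE$ and $D_w\partial_3\cE$ are combinations of terms
\[
\tr\big(\cA^i\alpha\,\cA^{2m-i}\,Y_0H_3Y_0^T\big),\qquad\alpha\in\{H,\omega\},\quad1\le i\le2m-1.
\]
Write $H_3=PH_3P+Z+Z^T$ by Lemma~\ref{L:split} with $R=\bB^T$ and $\tau=\delta^8$. The absolute value of the trace is at most
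\[
\big(\|\cA\alpha Y_{2m-i}\|_2+\|\cA\alpha Y_i\|_2\big)\|Z\bB^T\|_2+\|\cA\alpha\cA\|_2\|\bB PH_3P\bB^T\|_2,
\]
where $\|Z\bB^T\|_2^2\lesssim\delta^{-16\gamma}\Gamma(\bB^T,H_3)$ and $\|\bB PH_3P\bB^T\|_2^2\lesssim\delta^8\Gamma(\bB^T,H_3)$. By Lemma~\ref{L:energy}, the integral of the first summand is bounded by a constant times $\max_{0\le l\le2m}(V_0V_l)^{1/2}$. By Lemma~\ref{L:energy} and \eqref{E:crude}, the integral of the second summand is $O(\Delta)$.

This proves \eqref{E:system}.

\smallskip
\emph{Step 3: A maximum principle.} Let $K:=K_0\delta^{-8}$, where the large constant $K_0$ depends only on $\gamma$, and put
\[
\beta_m:=K^{-\gamma\sqrt m}\,V_m/V_0,\qquad m\ge0.
\]
Then $\beta_0=1$, and \eqref{E:crudeV} gives $\beta_m\le1$ for $m\ge\gamma^{-2}$. Suppose that $\sup_m\beta_m>1$. The supremum is then attained at some $m$ with $1\le m<\gamma^{-2}$. Every pair $(k,l)$ in \eqref{E:system} satisfies $\sqrt k+\sqrt l<2\sqrt m$, by strict concavity. Only finitely many triples $(k,l,m)$ are involved, so $\sqrt k+\sqrt l\le2\sqrt m-2c$ with some $c=c(\gamma)>0$. Hence \eqref{E:system} yields $\beta_m\lesssim K^{-c\gamma}\beta_m$, with a constant depending only on $\gamma$. This is impossible if $K_0$ is large enough. Consequently $\beta_1\le1$, that is,
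\[
V_1\le K^\gamma V_0\lesssim\delta^{-24\gamma}\Delta.
\]
The proof is complete.\qed

\section{Proof of Proposition \ref{P:main}}\label{S:prop}

Replace $A,B,C$ by their averages over the dyadic squares of side length $2^{-k}$, restricted to $[-2^k,2^k)^2$. This preserves the hypotheses, and $\Lambda_{u,s}$ converges to its original value as $k\to\infty$. By Fatou's lemma, we may thus work in the setting of Section~\ref{SS:setup}, and it suffices to bound $\iint|\Lambda_{u,s}|$ uniformly in $\cJ$, $a$ and $b$.

Let $\bA,\bB,\bC$ and $R_v$ be formed with all five widths equal to $2$, and put
\[
h_v:=\frac{\partial_v\mu[u_v,s]}{\mu[u_v,2s]}.
\]
The elementary inequalities $\sqrt s\,|g_s'|\le2g_{2s}$ and $g_s\le2g_{2s}$ give
\begin{equation}\label{E:widths}
\|h_v\|\le2\qquad\text{and}\qquad\mu[u_v,s]\le2\mu[u_v,2s].
\end{equation}
The weights $d_1,d_2$ cancel in the cyclic product, and so
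\[
\Lambda_{u,s}(A,B,C)=-\tr(h_1\bA h_2\bB h_3\bC).
\]
By Lemma~\ref{L:square}, we have $\|\bA\|\le1$, and Lemma~\ref{L:trace} applies. We compare each term on its right-hand side with an expression formed with other widths, which we mark by a circle.

Fix $v$. Take $\sigma_v=1$ and leave the other four widths equal to $2$. The weights do not change, and $R_v^\circ=(\mu_v^\circ/\mu_v)^{1/2}R_v$. Therefore
\[
(R_v^\circ)^TH_v^\circ R_v^\circ=R_v^Th_vR_v\qquad\text{and}\qquad(R_v^\circ)^TR_v^\circ\le2R_v^TR_v.
\]
Lemmas~\ref{L:order}(i) and \ref{L:energy} yield
\[
\iint\Gamma(R_v,h_v)\le2\iint\Gamma(R_v^\circ,H_v^\circ)\lesssim\Delta.
\]

Next,
\[
\|\bA h_2\bB\|_2^2=\sum_{x,z}\frac{\mu_1(x)\mu_3(z)}{d_1(x)}\Big(\sum_yA(x,y)B(y,z)\,\partial_2\mu[u_2,s](y)\Big)^2.
\]
This time, take $\sigma_2=\wt\sigma_2=1$ and leave the other three widths equal to $2$. Then $\|\bA^\circ H_2^\circ\bB^\circ\|_2^2$ is given by the same formula with $d_1^\circ$ in place of $d_1$, and $d_1^\circ\le2d_1$ by \eqref{E:widths}. Lemma~\ref{L:square} gives
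\[
\iint\|\bA h_2\bB\|_2^2\le2\iint\|\bA^\circ H_2^\circ\bB^\circ\|_2^2\lesssim\delta^{-24\gamma}\Delta.
\]
The term $\|\bC h_1\bA\|_2^2$ is handled in the same way, with $\sigma_1=\wt\sigma_1=1$. Since $\kappa^{-2\gamma}=\delta^{-4\gamma}$, we arrive at
\[
\iint|\Lambda_{u,s}(A,B,C)|\lesssim\delta^{1-24\gamma}\log(e/\delta).
\]
The choice $\gamma=\varepsilon/25$ finishes the proof.\qed

\section{Proof of Theorem \ref{T:triangular}}\label{S:triangular}

For a bounded measurable function $m$ on $\R^{2n}$, let $\|m\|_\cM$ be the least constant such that
\[
\Big|\int_{\R^{2n}}m(\xi)\wh{f_1}(\xi_1)\wh{f_2}(\xi_2)\wh{f_3}(-\xi_1-\xi_2)\,d\xi\Big|\le\|m\|_\cM\|f_1\|_{L^{p_1}}\|f_2\|_{L^{p_2}}\|f_3\|_{L^{p'}}
\]
for all Schwartz functions, where $\wh f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}dx$. This is the norm of the bilinear multiplier operator with symbol $m$. It satisfies Minkowski's integral inequality and is lower semicontinuous under bounded pointwise convergence. The symbol of $\cB_\theta$ is $-i\pi\sgn\langle\theta,\xi\rangle$.

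\subsection{Proof of \eqref{E:triangular}}
We first show that
\begin{equation}\label{E:strong}
\cN(A,B,C)\lesssim_{p_1,p_2}\|A\|_{L^{p'}(\R^2)}\|B\|_{L^{p_1}(\R^2)}\|C\|_{L^{p_2}(\R^2)}
\end{equation}
for bounded compactly supported functions, which we may assume to be real-valued. The functional $\cN$ is invariant under cyclic permutations of its arguments. It is multiplied by $r^2$ when all three functions are dilated by the factor $r$. Thus, for functions bounded by $1$ and vanishing outside sets of measure $2^j$, $2^k$ and $2^l$, Proposition~\ref{P:main} gives
\[
\cN\lesssim_\varepsilon2^{(1-\varepsilon)\min\{j,k,l\}+\varepsilon\max\{j,k,l\}}.
\]
Take $2\varepsilon=\min\{1/p',1/p_1,1/p_2\}$. Then the right-hand side is at most
\[
2^{j/p'+k/p_1+l/p_2}\,2^{-\varepsilon(\max\{j,k,l\}-\min\{j,k,l\})}.
\]
Let $A^*$ be the decreasing rearrangement of $A$. We can write $A=\sum_{j\in\Z}A_j$, where the $A_j$ are carried by disjoint sets of measure $2^j$ and $|A_j|\le A^*(2^j)$. The sequence $a_j:=2^{j/p'}A^*(2^j)$ has $\ell^{p'}$ norm comparable to $\|A\|_{L^{p'}}$. Decomposing $B$ and $C$ in the same way, we get
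\[
\cN(A,B,C)\lesssim\sum_{j,k,l}a_jb_kc_l\,2^{-\varepsilon(|k-j|+|l-j|)/2}.
\]
For fixed $k-j$ and $l-j$ we apply H\"older's inequality in $j$, and \eqref{E:strong} follows.

For $0<a<b<\infty$, consider the Schwartz function $K(t):=\int_a^bs^{1/2}g_{3s}'''(t)\,ds$. Since $g_s'*g_s'*g_s'=g_{3s}'''$, we have
\begin{equation}\label{E:kernel}
\int_{\R^3}A(x,y)B(y,z)C(z,x)K(x+y+z)\,dxdydz=\int_a^b\int_\Pi\Lambda_{u,s}(A,B,C)\,du\,\frac{ds}s.
\end{equation}
We pass to $\R^n$ by a standard change of variables, compare \cite{KTZ}. For $\zeta\in\R^n$ and $N>0$, let
\begin{align*}
A(x,y)&:=f_3(\zeta+x\theta_1+y\theta_2)\,\chi_{[-N,N]^2}(x,y),\\
B(y,z)&:=f_1(\zeta-(y+z)\theta_1+y\theta_2)\,\chi_{[-3N,3N]^2}(y,z),\\
C(z,x)&:=f_2(\zeta+x\theta_1-(x+z)\theta_2)\,\chi_{[-3N,3N]^2}(z,x).
\end{align*}
Put $J(t):=\int_{\R^n}f_1(\zeta-t\theta_1)f_2(\zeta-t\theta_2)f_3(\zeta)\,d\zeta$. We integrate \eqref{E:kernel} in $\zeta$, and use \eqref{E:strong} and H\"older's inequality, to obtain
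\[
\Big|\int_{[-N,N]^2}\int_{-3N}^{3N}(KJ)(x+y+z)\,dz\,dxdy\Big|\lesssim_{p_1,p_2}N^2\|f_1\|_{L^{p_1}}\|f_2\|_{L^{p_2}}\|f_3\|_{L^{p'}}.
\]
As $N\to\infty$, the inner integral converges, uniformly in $(x,y)\in[-N,N]^2$, to
\[
\int_\R K(t)J(t)\,dt=\int_{\R^{2n}}\wh K(\langle\theta,\xi\rangle)\wh{f_1}(\xi_1)\wh{f_2}(\xi_2)\wh{f_3}(-\xi_1-\xi_2)\,d\xi.
\]
Hence $\|\wh K(\langle\theta,\cdot\rangle)\|_\cM\lesssim_{p_1,p_2}1$. Finally,
\[
\wh K(\tau)=(2\pi i\tau)^3\int_a^bs^{1/2}e^{-6\pi^2s\tau^2}\,ds
\]
converges boundedly to a nonzero constant multiple of $\sgn\tau$ as $a\to0$ and $b\to\infty$. Therefore
\begin{equation}\label{E:sign}
\sup_{\theta\in\R^{2n}}\|\sgn\langle\theta,\cdot\rangle\|_\cM\lesssim_{p_1,p_2}1,
\end{equation}
which is \eqref{E:triangular}.

\subsection{Optimality of the range \eqref{E:range}}\label{SS:optimal}
We use the known fact that the triangular Hilbert transform contains all one-dimensional directions, see \cite{KTZ}. Suppose that \eqref{E:triangular} holds for $n=2$ and $\theta=(e_1,e_2)$. Given a unit vector $(\alpha,\beta)\in\R^2$ and $N>0$, we use the coordinates $\zeta=\alpha x+\beta y$ and $\zeta'=(\alpha y-\beta x)/N$. For Schwartz functions $f_1,f_2$ on $\R$, put $F_i(x,y):=f_i(\zeta)g_1(\zeta')$. Then
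\[
\cB_{(e_1,e_2)}(F_1,F_2)(x,y)=\pv\int_\R f_1(\zeta-\alpha t)f_2(\zeta-\beta t)\,g_1\Big(\zeta'+\frac{\beta t}N\Big)g_1\Big(\zeta'-\frac{\alpha t}N\Big)\frac{dt}t.
\]
For fixed $(\zeta,\zeta')$, this tends to $g_1(\zeta')^2\,\cB_{(\alpha,\beta)}(f_1,f_2)(\zeta)$ as $N\to\infty$. The Jacobian factors cancel in \eqref{E:triangular}, so Fatou's lemma shows that $\cB_{(\alpha,\beta)}$ is bounded on $\R$ with the same exponents.

Let $\mathsf Hf:=f*\pv\,1/t$. The directions $(1,0)$, $(0,1)$ and $(1,1)/\sqrt2$ give the operators
\begin{equation}\label{E:degenerate}
f_2\,\mathsf Hf_1,\qquad f_1\,\mathsf Hf_2,\qquad\mathsf H(f_1f_2).
\end{equation}
The first two can be bounded only if $\mathsf H$ is bounded on $L^{p_1}$ and on $L^{p_2}$. Hence $1<p_1,p_2<\infty$. The third one forces $p>1$, since $|\mathsf H(f_1f_2)(\zeta)|\sim|\zeta|^{-1}$ at infinity when $\int f_1f_2\ne0$.\qed

\section{Proof of Theorem \ref{T:rough}}\label{S:rough}

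We follow the plan of the linear proofs in \cite{CZ,Co,RW}. The odd part is handled by rotations, and the even part is reduced to odd kernels by the Riesz transforms on $\R^{2n}$. These transforms do not preserve tensor products, so the reduction needs an additional lemma.

\subsection{The odd part}
If $\Omega$ is odd, polar coordinates give
\begin{equation}\label{E:rotations}
T_\Omega(f_1,f_2)(x)=\frac{|\Sph|}2\int_{\Sph}\Omega(\theta)\,\cB_\theta(f_1,f_2)(x)\,d\nu(\theta).
\end{equation}
Theorem~\ref{T:triangular} and Minkowski's inequality yield \eqref{E:rough} in this case.

The converse statement also follows from \eqref{E:rotations}. The function $\theta\mapsto\cB_\theta(f_1,f_2)(x)$ is continuous and odd on $\Sph$. Let $\Omega$ approximate the difference of the Dirac masses at $\theta$ and $-\theta$. By Fatou's lemma, \eqref{E:rough} for odd kernels implies the boundedness of each $\cB_\theta$. The choices $\theta=(e_1,0)$, $(0,e_1)$ and $(e_1,e_1)/\sqrt2$ give the operators \eqref{E:degenerate}, with $\mathsf H$ acting in the first variable. As in Section~\ref{SS:optimal}, this forces \eqref{E:range}.

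\subsection{Multiplication by smooth homogeneous symbols}

\begin{lemma}\label{L:module}
Assume \eqref{E:range}, and let $\sigma$ be smooth and homogeneous of degree zero on $\R^{2n}\setminus\{0\}$. Then $\|\sigma m\|_\cM\lesssim_{\sigma,p_1,p_2}\|m\|_\cM$ for every bounded measurable $m$.
\end{lemma}

\begin{proof}
We use the expansion of Coifman and Meyer \cite{CM}. Put $\xi_3:=-\xi_1-\xi_2$. At each point of the unit sphere, at least two of $\xi_1,\xi_2,\xi_3$ are nonzero, and any two of them can serve as coordinates on $\R^{2n}$. By a homogeneous partition of unity, we may assume that $|\xi_i|\sim|\xi_j|\sim|\xi|$ on the support of $\sigma$ for a fixed pair $i\ne j$. The three cases are symmetric, as $p_1,p_2,p'\in(1,\infty)$, and we take $(i,j)=(1,2)$.

Write $\sigma=\sum_{l\in\Z}\sigma_0(2^{-l}\cdot)$, where $\sigma_0$ is smooth and supported in $\{|\xi_1|\sim|\xi_2|\sim1\}$. Expanding $\sigma_0$ in a Fourier series on a cube of large side length $L$, we get
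\[
\sigma_0(\xi)=\sum_{k_1,k_2\in\Z^n}c_{k_1,k_2}\,\psi_{k_1}(\xi_1)\psi_{k_2}(\xi_2),\qquad\psi_k(\zeta):=\psi(\zeta)e^{2\pi i\langle k,\zeta\rangle/L},
\]
with $\psi\in C_c^\infty(\R^n\setminus\{0\})$ and rapidly decreasing coefficients. If $r_l$ are independent random signs, then
\[
\sum_{|l|\le N}\psi_{k_1}(2^{-l}\xi_1)\psi_{k_2}(2^{-l}\xi_2)=\mathbb E\prod_{i=1}^2\Big(\sum_{|l|\le N}r_l\,\psi_{k_i}(2^{-l}\xi_i)\Big).
\]
By Mikhlin's theorem, the $i$-th factor is a linear Fourier multiplier on $L^{p_i}(\R^n)$ of norm $O((1+|k_i|)^n)$, uniformly in $N$ and in the signs. It can be absorbed into $f_i$. We sum over $k_1,k_2$ and let $N\to\infty$.
\end{proof}

\subsection{The even part}
If $\Omega_e=\sum_jc_ja_j$ is an atomic decomposition, then also $\Omega_e=\sum_jc_j(a_j)_e$. For fixed $f_1,f_2$ and $x$, the value $T_\Omega(f_1,f_2)(x)$ depends continuously on the function $\Omega\in L^1(\Sph)$ of mean zero. It therefore suffices to bound $T_\Omega$ uniformly when $\Omega$ is the even part of an atom $a$.

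Suppose that $a$ is associated with a cap of radius $r$. We cut the shell $\{1\le|y|<e\}$ into $O(1/r)$ concentric shells of width at most $r$. The restriction of $a(y/|y|)|y|^{-2n}$ to each of them has integral zero, is supported in a ball of radius $O(r)$, and is bounded by $r\cdot r^{-2n}$. Hence it has norm $O(r)$ in $H^1(\R^{2n})$. Consequently, the even function
\[
k(y):=\Omega(y/|y|)|y|^{-2n}\chi_{\{1\le|y|<e\}}
\]
has norm $O(1)$ in $H^1(\R^{2n})$. Its Riesz transforms $k_1,\dots,k_{2n}$ are therefore odd and satisfy $\|k_j\|_{L^1(\R^{2n})}\lesssim_n1$, see \cite[Chapter III]{St}. If $\xi^{(j)}$ denotes the $j$-th scalar coordinate of $\xi\in\R^{2n}$, then $\wh k(\xi)=\sum_ji\xi^{(j)}|\xi|^{-1}\wh{k_j}(\xi)$, and so
\begin{equation}\label{E:even}
\int_{1/N}^N\wh k(t\xi)\,\frac{dt}t=\sum_{j=1}^{2n}\frac{\xi^{(j)}}{|\xi|}\int_{\R^{2n}}k_j(y)\int_{1/N}^N\sin\big(2\pi t\langle y,\xi\rangle\big)\,\frac{dt}t\,dy.
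\end{equation}
The left-hand side is the Fourier transform of the product of $\Omega(y/|y|)|y|^{-2n}$ and a radial cutoff which increases to $1$ as $N\to\infty$. It thus converges to the symbol $m$ of $T_\Omega$ in the sense of tempered distributions. The right-hand side of \eqref{E:even} converges boundedly, and we conclude that
\[
m(\xi)=\frac\pi2\sum_{j=1}^{2n}\frac{\xi^{(j)}}{|\xi|}\int_{\R^{2n}}k_j(y)\sgn\langle y,\xi\rangle\,dy.
\]
Lemma~\ref{L:module} and \eqref{E:sign} give $\|m\|_\cM\lesssim\sum_j\|k_j\|_{L^1(\R^{2n})}\lesssim1$, with constants depending only on $n,p_1,p_2$. This completes the proof of Theorem~\ref{T:rough}.\qed

\begin{thebibliography}{99}

\bibitem{Bh}
R. Bhatia, \emph{Matrix Analysis}, GTM \textbf{169}, Springer, 1997.

\bibitem{CZ}
A. P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. \textbf{78} (1956), 289--309.

\bibitem{Cen}
X. Cen, \emph{Sharp logarithmic bounds and endpoint estimates for multilinear rough singular integral operators}, preprint, arXiv:2612.01785.

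\bibitem{CM}
R. R. Coifman and Y. Meyer, \emph{Au del\`a des op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque \textbf{57} (1978).

\bibitem{CW}
R. R. Coifman and G. Weiss, \emph{Extensions of Hardy spaces and their use in analysis}, Bull. Amer. Math. Soc. \textbf{83} (1977), 569--645.

\bibitem{Co}
W. C. Connett, \emph{Singular integrals near $L^1$}, Proc. Sympos. Pure Math. \textbf{35}, Part 1 (1979), 163--165.

\bibitem{DX}
B. Dan and Q. Xue, \emph{Endpoint criteria for one-dimensional bilinear rough singular integrals}, preprint, arXiv:2607.17207.

\bibitem{DT}
C. Demeter and C. Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. \textbf{132} (2010), 201--256.

\bibitem{DGHST}
G. Diestel, L. Grafakos, P. Honz\'ik, Z. Si, and E. Terwilleger, \emph{Method of rotations for bilinear singular integrals}, Commun. Math. Anal., Conf. \textbf{3} (2011), 99--107.

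\bibitem{DPS}
G. Dosidis, B. Park, and L. Slav\'ikov\'a, \emph{Bilinear rough singular integrals near the critical integrability via sharp Fourier multiplier criteria}, arXiv:2402.15785.

\bibitem{DS}
G. Dosidis and L. Slav\'ikov\'a, \emph{Multilinear singular integrals with homogeneous kernels near $L^1$}, Math. Ann. \textbf{389} (2024), 2259--2271.

\bibitem{Du}
P. Durcik, \emph{An $L^4$ estimate for a singular entangled quadrilinear form}, Math. Res. Lett. \textbf{22} (2015), 1317--1332.

\bibitem{DKST}
P. Durcik, V. Kova\v c, K. A. \v Skreb, and C. Thiele, \emph{Norm variation of ergodic averages with respect to two commuting transformations}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 658--688.

\bibitem{DKT}
P. Durcik, V. Kova\v c, and C. Thiele, \emph{Power-type cancellation for the simplex Hilbert transform}, J. Anal. Math. \textbf{139} (2019), 67--82.

\bibitem{GHH}
L. Grafakos, D. He, and P. Honz\'ik, \emph{Rough bilinear singular integrals}, Adv. Math. \textbf{326} (2018), 54--78.

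\bibitem{Haar}
A. Haar, \emph{The interplay of shifted square and maximal function estimates in the context of multilinear Fourier multipliers}, preprint, arXiv:2512.01599.

\bibitem{HP}
D. He and B. Park, \emph{Improved estimates for bilinear rough singular integrals}, Math. Ann. \textbf{386} (2023), 1951--1978.

\bibitem{Ko}
V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. \textbf{28} (2012), 1143--1164.

\bibitem{KTZ}
V. Kova\v c, C. Thiele, and P. Zorin-Kranich, \emph{Dyadic triangular Hilbert transform of two general functions and one not too general function}, Forum Math. Sigma \textbf{3} (2015), e25.

\bibitem{LT}
M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. (2) \textbf{146} (1997), 693--724.

\bibitem{OA}
OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint, September 24, 2026, \url{https://github.com/openai/math}.

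\bibitem{RW}
F. Ricci and G. Weiss, \emph{A characterization of $H^1(\Sigma_{n-1})$}, Proc. Sympos. Pure Math. \textbf{35}, Part 1 (1979), 289--294.

\bibitem{St}
E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{UW}
G. Uraltsev and M. Warchalski, \emph{The full range of uniform bounds for the bilinear Hilbert transform}, preprint, arXiv:2205.09851.

\bibitem{ZK}
P. Zorin-Kranich, \emph{Cancellation for the simplex Hilbert transform}, Math. Res. Lett. \textbf{24} (2017), 581--592.

\end{thebibliography}

\end{document}
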